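\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\xb}{\mathbf{x}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\title[Self-expanders and the HOMFLYPT polynomial]{Self-expanders asymptotic to knotted cones and the HOMFLYPT polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We count the self-expanding planes of mean curvature flow that are asymptotic to the cone in $\R^4$ over a generic knot. When they are signed by their Morse index and graded by their double points, their generating function is the zeroth coefficient of the HOMFLYPT polynomial of the knot. In particular, the knot type of a cone can by itself force the flow out of it to be non-unique. The same formula counts the solutions of the classical Plateau problem in the four-ball.
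\end{abstract}
\maketitle

\section{Introduction}
An immersed surface $\Sigma\subset\R^4$ is a \emph{self-expander} if its mean curvature vector satisfies
\begin{equation}\label{Exp}
\mathbf H_\Sigma=\frac{\xb^\perp}{2}.
\end{equation}
This says that $\{\sqrt t\,\Sigma\}_{t>0}$ is a mean curvature flow. It also says that $\Sigma$ is a critical point of $\int_\Sigma e^{|\xb|^2/4}$. When $\Sigma$ is asymptotic to a cone, the flow is one way of resolving the singularity of that cone.

Bernstein and Wang \cite{BW1} proved that asymptotically conical self-expanding hypersurfaces form a Banach manifold, on which the map recording the cone is Fredholm of index $0$. They went on to construct a degree for this map \cite{BW2,BW3}. One would like such a degree to tell, from topology alone, in how many ways the flow can leave a cone. For a connected link in $\R^3$ there is little for it to detect, as the link can be deformed to a great circle. In $\R^4$ the link is a knot. We show that the degree then has a natural grading, and we compute it for surfaces of genus zero.

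Throughout, a \emph{knot} is a smooth embedded closed curve $K\subset\mathbb S^3$, and $\mathcal C(K)$ is the cone over it. An \emph{expanding plane asymptotic to $K$} is a proper, possibly branched, immersion of a simply connected surface whose image $\Sigma$ satisfies \eqref{Exp}, and for which $\rho\Sigma\to\mathcal C(K)$ in $C^1_{loc}(\R^4\setminus\{\mathbf 0\})$, with multiplicity one, as $\rho\to0$. If $\Sigma$ has no branch points, let $I(\Sigma)$ be its algebraic number of double points and $\ind(\Sigma)$ its Morse index. We call $\Sigma$ \emph{non-degenerate} if it has no non-zero normal Jacobi field of size $o(|\xb|)$. We call $K$ \emph{regular} if every expanding plane asymptotic to $K$ is unbranched and non-degenerate.

Normalize the HOMFLYPT polynomial $\mathsf P(a,\mathsf z)$ by $a^{-1}\mathsf P_+-a\mathsf P_-=\mathsf z\mathsf P_0$ and $\mathsf P_{\mathrm{unknot}}=1$. The \emph{zeroth coefficient polynomial} of $K$ is the Laurent polynomial $\Gamma_K$ with $\Gamma_K(a^2)=\mathsf P_K(a,0)$.

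\begin{thm}\label{Main}
The regular knots are open and dense in the $C^\infty$ topology. If $K$ is regular, then there are finitely many expanding planes asymptotic to $K$, and
$$
\sum_\Sigma(-1)^{\ind(\Sigma)}q^{I(\Sigma)}=\Gamma_K(q).
$$
\end{thm}

\begin{cor}\label{Cor1}
Write $\Gamma_K=\sum c_jq^j$. If $K$ is regular, then at least $|c_j|$ smooth self-similar flows with $j$ algebraic double points come out of $\mathcal C(K)$. If $\Gamma_K\ne1$, there are at least three such flows in total.
\end{cor}

For example, the positive trefoil has $\Gamma=2q-q^2$. The cone over a generic positive trefoil therefore has two expanders with $I=1$ and an unstable one with $I=2$. A generic connected sum of $n$ such trefoils has at least $3^n$ expanders. Something remains true without genericity.

\begin{cor}\label{Cor2}
If $K$ is any knot with $\Gamma_K\neq1$, then either some expanding plane asymptotic to $K$ is branched, or there are at least two smooth ones.
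\end{cor}

The proof passes through the Plateau problem, where the formula is of independent interest.

\begin{thm}\label{Plateau}
Let $K$ be a knot. Suppose that all minimal discs in Euclidean $\R^4$ spanning $K$ are immersed and non-degenerate. Then $\sum_f(-1)^{\ind(f)}q^{I(f)}=\Gamma_K(q)$, the sum being over these discs. The same holds for self-expanding discs spanning $RK$, for every $R>0$.
\end{thm}

The hypothesis holds for an open dense set of curves near any given knot, and the formula holds for these as well; see Proposition \ref{Degree}. At $q=1$ the Euclidean formula is Tromba's Morse equality \cite{Tr}, which rests on the index theorem of B\"ohme and Tromba \cite{BT}.

The idea of grading such a count by double points is due to Fine \cite{Fi}. He proved that the number of minimal discs in $\mathbb H^4$ with a given knot at infinity and a given number of double points is a knot invariant. He conjectured, in analogy with the work of Ekholm and Shende \cite{ES} on holomorphic curves, that counts of this kind assemble into the HOMFLYPT polynomial. Theorems \ref{Main} and \ref{Plateau} establish the genus zero part of this prediction for self-expanders and for Euclidean space. We do not treat higher genus or $\mathbb H^4$. Recent constructions of self-expanders in $\R^3$ with complicated topology appear in \cite{HMW,MW}.

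Our main task is to compute the invariant. We put the knot in the form of a closed braid and collapse it onto a multiply covered circle. A Rellich type inequality (Lemma \ref{Rellich}) shows that the minimal discs do not degenerate as this happens. They converge to the critical points of an explicit function on a finite dimensional Hurwitz space. There the skein relation becomes an elementary statement about degrees, and no gluing of minimal surfaces is needed. For the remaining steps we use White's degree theory \cite{Wh} and follow the plan of \cite{BW1}.

The paper is arranged as follows. Section \ref{NotSec} collects notation. Section \ref{DegSec} constructs the graded degree for the Plateau problem. Section \ref{BraidSec} reduces it to Hurwitz space, and Section \ref{SkeinSec} proves the skein relation and Theorem \ref{Plateau}. Section \ref{EndSec} studies conical ends, and Section \ref{CountSec} proves Theorem \ref{Main}. A unique continuation result is deferred to the appendix.

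\section{Notation}\label{NotSec}
We identify $\R^4$ with $\C^2$, write $r=|\xb|$ and $S_R=\partial B_R$, and let $D\subset\C$ be the unit disc. On $\partial D$, a prime or a subscript $\vartheta$ denotes the angular derivative, and a subscript $\nu$ the outward normal derivative.

\subsection{Minimal discs}
For $\lambda\ge0$ let $g_\lambda$ be the Euclidean metric multiplied by $e^{\lambda r^2/4}$. It is complete and has non-positive curvature. Its minimal surfaces solve $\mathbf H=\lambda\xb^\perp/2$, so for $\lambda>0$ they are rescaled self-expanders. They satisfy
\begin{equation}\label{Sub}
\Delta_\Sigma r^2=4+\lambda|\xb^\perp|^2.
\end{equation}
A \emph{disc spanning} an embedded closed curve $\gamma$ is a weakly conformal harmonic map $f\colon\bar D\to(\R^4,g_\lambda)$ with $f|_{\partial D}=\gamma\circ\sigma$, where $\sigma$ is weakly monotone of degree one. Discs that differ by an element of $\mathrm{Aut}(D)$ are identified.

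The pair $(\lambda,\gamma)$ is \emph{admissible} if no spanning disc has a boundary branch point or an interior point on $\gamma$. It is \emph{regular} if, in addition, every spanning disc is immersed and has no non-zero normal Jacobi field vanishing on $\partial D$. By \eqref{Sub} and the Hopf lemma, curves in any $S_R$ are admissible. For $\lambda=0$ the same is true of curves with non-constant first coordinate in $\{|x_1|^2+c|x_2|^2=1\}\subset\C^2$, $0\le c\le1$.

For an immersed disc $f$ spanning an admissible curve, $I(f)$ is the signed number of double points of a generic small perturbation. It is locally constant in the $C^1$ topology.

\subsection{The linearized equations}\label{LinSec}
Let $f$ be a disc whose branch points $p_1,\dots,p_k$ are interior and have orders $b_1,\dots,b_k$. Put $b=\sum b_i$. Since $\nabla_{\bar z}f_z=0$, we have $f_z=\prod(z-p_i)^{b_i}Z$, where $Z$ is smooth and nowhere zero. Hence the tangent and normal planes extend smoothly across the $p_i$. After multiplication by the conformal factor, the Jacobi operator $J$ is the normal Laplacian on $D$ plus a smooth symmetric potential.

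Write a vector field along $f$ as $V=v+\re(\alpha Z)$ with $v$ normal. Then $V$ solves the linearized equations for a conformal harmonic map if and only if
\begin{equation}\label{Lin}
Jv=0\quad\text{and}\quad\alpha_{\bar z}=\ell(v).
\end{equation}
Here $\ell$ is a smooth linear bundle map, and the second equation is $\langle\nabla_zV,Z\rangle=0$. It can be solved for any prescribed conormal component of $V$ along $\partial D$. Two such solutions differ by a meromorphic vector field that is tangent to $\partial D$ and has poles of order at most $b_i$ at $p_i$. These fields form a space of real dimension $3+2b$, and their principal parts are arbitrary.

Suppose that $f$ is immersed. The second variation of energy exceeds that of area by a weighted $L^2$ norm, squared, of $\alpha_{\bar z}-\ell(v)$. So the energy, as a function of $\sigma$ modulo $\mathrm{Aut}(D)$, has the same index and nullity at $f$ as the area; cf.\ \cite{EM}.

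\subsection{Closed braids}
An \emph{$m$-braid} is a smooth map $\beta\colon\R/2\pi m\mathbb Z\to\C$ with $\beta(\theta+2\pi l)\neq\beta(\theta)$ for all $\theta$ and $0<l<m$. Its closure is the knot
$$
\theta\mapsto\big((1-\varepsilon^2|\beta|^2)^{1/2}e^{i\theta},\varepsilon\beta(\theta)\big),\qquad\varepsilon\text{ small}.
$$
By Alexander's theorem every knot type is such a closure. The writhe $w(\beta)$ is the winding number, over $[0,2\pi]$, of $\prod_{l\ne l'}(\beta(\theta+2\pi l)-\beta(\theta+2\pi l'))$.

Let the knots $K_\pm$ differ at one crossing. The oriented smoothing of that crossing has two components $K_1,K_2$, with linking number $\mathrm{lk}$. The lowest term of its HOMFLYPT polynomial is $\mathsf z^{-1}(a^{-1}-a)a^{2\,\mathrm{lk}}\Gamma_{K_1}\Gamma_{K_2}$ by \cite{LM}. Therefore
\begin{equation}\label{Skein}
\Gamma_{K_+}-q\Gamma_{K_-}=(1-q)q^{\mathrm{lk}}\Gamma_{K_1}\Gamma_{K_2}.
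\end{equation}
Crossing changes unknot any closed braid, and $K_1,K_2$ are closed braids with fewer crossings. So $\Gamma$ is the only knot invariant that equals $1$ on the unknot and satisfies \eqref{Skein} at crossings of closed braids. The same induction gives $\Gamma_K(1)=1$ and $\Gamma_K'(1)=0$.

\section{A graded degree for the Plateau problem}\label{DegSec}

\begin{lem}\label{Compact}
Let $\lambda_i\to\lambda$, and let $\gamma_i\to\gamma$ in $C^{4,\alpha}$ be embedded curves. Any sequence of $g_{\lambda_i}$-minimal discs spanning $\gamma_i$ has a subsequence that converges, modulo $\mathrm{Aut}(D)$, in $C^4(\bar D)$ to a disc spanning $\gamma$. Admissibility and regularity are open conditions on $(\lambda,\gamma)$.
\end{lem}
\begin{proof}
By \eqref{Sub} the discs are uniformly bounded and have bounded area. Impose a three-point condition. The Courant--Lebesgue lemma makes the boundary values equicontinuous, and non-positive curvature then does the same for the maps. The boundary estimates of Heinz and Hildebrandt \cite{HH,DHT} give the convergence. A limit without boundary branch points is uniformly locally injective near $\partial D$, so admissibility is open. Branch points and Jacobi fields pass to limits, so regularity is open.
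\end{proof}

In the next two statements curves vary in the Sobolev space $H^\kappa(\mathbb S^1;\R^4)$, with $\kappa$ large. Given a disc $f$ spanning an admissible curve, let $\cV$ be the space of pairs $(\dot\gamma,v)$ with $Jv=0$ and $v=(\dot\gamma\circ\sigma)^\perp$ on $\partial D$.

\begin{lem}\label{Jets}
\begin{enumerate}
\item The map $(\dot\gamma,v)\mapsto\dot\gamma$ on $\cV$ is Fredholm of index $0$.
\item In a smooth normal frame, the real vectors $v(p_i)$ and the complex vectors $\partial_z^jv(p_i)$, $1\le j\le b_i$, can be prescribed arbitrarily within $\cV$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\cK$ be the Dirichlet kernel of $J$. Boundary data extend to a Jacobi field exactly when they are orthogonal to $\partial_\nu\cK$. By unique continuation $\partial_\nu$ is injective on $\cK$. This proves (1).

Suppose that a non-trivial real combination $T$ of the functionals in (2) annihilates $\cV$. Then $T$ annihilates $\cK$, so $T=Ju$ for a distribution $u$ that vanishes on $\partial D$. Green's formula shows that $\partial_\nu u\in\partial_\nu\cK$. Subtracting an element of $\cK$, we may assume that $\partial_\nu u=0$. By unique continuation, $u$ is supported at the $p_i$. Hence the top order part of $T$ at each $p_i$ is divisible by $\partial_z\partial_{\bar z}$. This is impossible for a non-zero operator of the form $\re(c\,\partial_z^j)$.
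\end{proof}

For $\lambda=0$ the following is contained in \cite{BT}.

\begin{prop}\label{Branch}
Fix $\lambda$. The admissible curves that span a branched disc are covered by the images of countably many $C^1$ Fredholm maps of index at most $-2$.
\end{prop}
\begin{proof}
For $\sigma\in H^2(\partial D;\mathbb S^1)$, let $f$ be the harmonic map with boundary values $\gamma\circ\sigma$. It is unique and depends smoothly on these values, because the curvature is non-positive. Set
$$
\Psi(\gamma,\sigma)=\langle f_\nu,\gamma'\circ\sigma\rangle_{g_\lambda}\in H^1(\partial D).
$$
This map is of class $C^{\kappa-3}$. When $\sigma$ is a diffeomorphism, $\Psi=0$ if and only if $f$ is conformal. The operator $D_\sigma\Psi$ is a positive function times the Dirichlet-to-Neumann operator, plus a compact operator. So it is Fredholm.

Fix a zero of $\Psi$ with branch orders $b_1,\dots,b_k$. Compose $\Psi$ with a projection onto the range of $D\Psi$ at this point. The implicit function theorem gives a manifold $\mathcal M$ that contains all nearby zeros of $\Psi$ and has tangent space $\ker D\Psi$ at the given one. This tangent space consists of solutions of \eqref{Lin}. By Lemma \ref{Jets}(1) and Section \ref{LinSec}, the projection from $\mathcal M$ to curves has index $3+2b$.

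On $\mathcal M\times D^k$ consider the map $G=(\partial_z^jf(p_i))_{1\le i\le k,\,1\le j\le b_i}$. It vanishes on discs with a branch point of order $b_i$ at each $p_i$. We claim that $DG$ has rank at least $6b$. Project $\partial_z^jV(p_i)$ onto the span of $Z(p_i)$ and the complexified normal plane. By \eqref{Lin}, the result is given by $\partial_z^j\alpha(p_i)$ and $\partial_z^jv(p_i)$, plus terms in $\partial_z^l\alpha(p_i)$ and $\partial_z^lv(p_i)$ with $l<j$. The derivatives of $v$ are arbitrary by Lemma \ref{Jets}(2). Those of $\alpha$ with $j<b_i$ are arbitrary because principal parts are. Finally, moving $p_i$ changes the entry $j=b_i$ by an arbitrary multiple of $Z(p_i)$. The system is triangular, and the claim follows.

The three directions along $\mathrm{Aut}(D)$ lie in $\ker DG$, so a three-point condition imposes three more independent equations. Thus the nearby discs with the same branch orders lie in a manifold whose projection to curves has index at most
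$$
(3+2b)+2k-6b-3=2k-4b\le-2.
$$
By separability, countably many such manifolds suffice.
\end{proof}

\begin{prop}\label{Degree}
For each $\lambda$, the regular curves are $C^4$-dense among smooth admissible curves. There is a locally constant function $\cN$ on smooth admissible pairs such that, for regular pairs,
$$
\cN(\lambda,\gamma)=\sum_f(-1)^{\ind(f)}q^{I(f)}.
$$
\end{prop}
\begin{proof}
We use the following results of White \cite{Wh}. The $C^{4,\alpha}$ minimal immersions of $\bar D$, modulo diffeomorphisms fixing the boundary, form a Banach manifold. The boundary map is Fredholm of index $0$, and its regular values are dense. If it maps an open subset properly to a connected open set of curves, then $\sum(-1)^{\ind}$ over the preimages in that subset of a regular value does not depend on the value.

Fix $\lambda$, and let $\mathcal W$ be the open set of admissible curves that span no branched disc. Lemma \ref{Compact} shows that the boundary map is proper over $\mathcal W$. It remains so on each of the open and closed subsets $\{I=j\}$. Hence the displayed sum is constant on the regular curves in each component of $\mathcal W$. By Proposition \ref{Branch} and Smale's transversality theorem \cite{Sm}, $\mathcal W$ is dense. Moreover, a path of admissible curves with smooth endpoints in $\mathcal W$ can be perturbed into $\mathcal W$. This defines $\cN(\lambda,\cdot)$ as a locally constant function. Near a regular pair the sum is also independent of $\lambda$, by Lemma \ref{Compact} and the implicit function theorem. As every $\lambda$ has a dense set of regular curves, $\cN$ is locally constant in both variables.
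\end{proof}

In particular, $\cN(\lambda,RK)$ depends only on the knot type of $K$, and we denote it by $\cN_K$. A round circle spans only the flat disc, which is stable. So $\cN_{\mathrm{unknot}}=1$.

\section{Minimal discs spanning thin braids}\label{BraidSec}
Throughout this section $\lambda=0$. For an $m$-braid $\beta$, consider the curves $\gamma_\varepsilon(\theta)=(e^{i\theta},\varepsilon\beta(\theta))$. Letting $c$ go from $1$ to $0$ in the hypersurfaces $\{|x_1|^2+c|x_2|^2=1\}$ joins the closure of $\beta$ to $\gamma_\varepsilon$ through admissible curves. So $\cN(0,\gamma_\varepsilon)$ is the invariant $\cN_\beta$ of the closure. We compute it by letting $\varepsilon\to0$.

\subsection{The limiting problem}
For $\sigma\colon\partial D\to\R/2\pi m\mathbb Z$ of degree one, let $P$ and $u$ be the harmonic extensions of $e^{i\sigma}$ and $\beta\circ\sigma$. The energy of $(P,\varepsilon u)$ is
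\begin{equation}\label{Energy}
\pi m+2\int_D|P_{\bar z}|^2+\varepsilon^2W_\beta(\sigma),\qquad W_\beta(\sigma)=\frac12\int_D|\nabla u|^2.
\end{equation}
Let $\cH_m$ be the set of $\sigma$ for which $P$ is holomorphic, modulo $\mathrm{Aut}(D)$. For such $\sigma$ the map $P$ is a Blaschke product of degree $m$, which we denote by $B$. The space $\cH_m$ is a manifold of real dimension $2m-2$. It parametrizes the $m$-sheeted branched covers of $D$ by a disc whose boundary is identified with $\R/2\pi m\mathbb Z$.

Call $\sigma\in\cH_m$ \emph{simple} if $B'$ has $m-1$ distinct zeros $z_j$. On the simple locus the branch values $\zeta_j=B(z_j)$ are local complex coordinates. In this subsection $\beta$ may be any smooth function.

Let $\varphi=u_z\bar u_z$, where $\bar u_z=\partial_z\bar u$. This function is holomorphic, and on $\partial D$
\begin{equation}\label{Hopf}
4z^2\varphi=|u_\nu|^2-|u_\vartheta|^2-2i\langle u_\nu,u_\vartheta\rangle.
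\end{equation}
Along $\cH_m$ we have $\dot W_\beta=\oint\langle u_\nu,u_\vartheta\rangle\dot\sigma/\sigma'\,d\vartheta$. By \eqref{Hopf} this equals $2\operatorname{Im}\oint\varphi\dot B/B'\,dz$. The principal parts of $\dot B/B'$ are arbitrary. Hence $\sigma$ is critical for $W_\beta|_{\cH_m}$ if and only if $\varphi/B'$ is holomorphic. On the simple locus,
\begin{equation}\label{dW}
dW_\beta=4\pi\re\sum_j\frac{u_z(z_j)\,\bar u_z(z_j)}{B''(z_j)}\,d\zeta_j.
\end{equation}

A critical point is \emph{regular} if it is simple and non-degenerate, and exactly one of $u_z,\bar u_z$ vanishes at each $z_j$. We then let $n(\sigma)$ be the number of $j$ with $u_z(z_j)=0$. We call $\beta$ \emph{regular} if all critical points are regular.

Let $Z_n$ be the set of pairs $(\sigma,S)$, where $\sigma$ is simple and $S$ is a set of $n$ zeros of $B'$. Orient $Z_n$ by the coordinates $\zeta_j$. The complex vector bundle $\bigoplus_jT^*_{z_j}D$ over $Z_n$ has the section
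$$
\fs_\beta=\big((u_z(z_j))_{z_j\in S},\ (\bar u_z(z_j))_{z_j\notin S}\big).
$$
By \eqref{dW}, a regular critical point with $n(\sigma)=n$ corresponds to exactly one zero of $\fs_\beta$. Near that zero, $\nabla W_\beta$ is obtained from $\fs_\beta$ by multiplying each entry by a non-zero complex function and conjugating. Therefore
\begin{equation}\label{Sign}
(-1)^{\ind_\sigma W_\beta}=(-1)^{m-1}\deg_\sigma\fs_\beta.
\end{equation}

\begin{lem}\label{Generic}
A generic perturbation of $\beta$, supported in any given arc, is regular.
\end{lem}
\begin{proof}
Fix $\sigma$. By such perturbations one can prescribe any finite jets of $u_z$ and $\bar u_z$ at finitely many points. Otherwise a non-trivial combination of derivatives of the Poisson kernel would vanish on an arc. By analyticity it would vanish on the whole circle, which is absurd.

The covers with $k$ distinct ramification points form a manifold of dimension $2k$. On it, criticality means that the orders of vanishing of $u_z$ and $\bar u_z$ add up to at least that of $B'$. For each way of dividing up the orders, this is $m-1$ independent complex conditions on $\beta$. By parametric transversality, for generic $\beta$ there are no solutions with $k<m-1$, there are none with additional vanishing, and the zeros of $\fs_\beta$ are non-degenerate.
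\end{proof}

\subsection{Passing to the limit}

\begin{lem}\label{Rellich}
Suppose that $\sigma$ is a critical point of $W_\beta|_{\cH_m}$, or that $(P,\varepsilon u)$ is a minimal disc spanning $\gamma_\varepsilon$. Then
$$
\int_D|\nabla u|^2\le\|\beta\|_{L^2}\|\beta'\|_{L^2}.
$$
In the second case, $\int_D|\nabla P|^2\le2\pi m+C_\beta\varepsilon^2$.
\end{lem}
\begin{proof}
In both cases $\sigma'>0$. We claim that
\begin{equation}\label{Rel}
\oint\frac{|u_\nu|^2}{\sigma'}\,d\vartheta\le\|\beta'\|^2_{L^2}.
\end{equation}
In the first case $\oint\varphi B/B'\,dz=0$. On $\partial D$ we have $B/B'=z/\sigma'$, so \eqref{Hopf} gives equality in \eqref{Rel}.

In the second case, conformality on $\partial D$ reads
\begin{equation}\label{Conf}
|P_\nu|^2+\varepsilon^2|u_\nu|^2=(\sigma')^2\big(1+\varepsilon^2|\beta'\circ\sigma|^2\big).
\end{equation}
As $|P|=1$ on $\partial D$,
$$
\oint|P_\nu|\ge\oint\langle P,P_\nu\rangle=\int_D|\nabla P|^2\ge2\pi m=\oint\sigma'.
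$$
By the Cauchy--Schwarz inequality, $\oint|P_\nu|^2/\sigma'\ge\oint\sigma'$. Divide \eqref{Conf} by $\sigma'$ and integrate. The terms of order one drop out, and what remains is \eqref{Rel}.

The first assertion now follows from $\int|\nabla u|^2=\oint\langle u,u_\nu\rangle$ and the Cauchy--Schwarz inequality. The second follows from $\int|\nabla P|^2\le\oint|P_\nu|$ and \eqref{Conf}.
\end{proof}

\begin{prop}\label{Reduce}
If $\beta$ is a regular $m$-braid, then $W_\beta|_{\cH_m}$ has finitely many critical points, and
$$
\cN_\beta=q^{(w(\beta)-m+1)/2}\,\mathcal A_\beta,\qquad\mathcal A_\beta=\sum_\sigma(-1)^{\ind_\sigma W_\beta}q^{n(\sigma)}.
$$
\end{prop}
\begin{proof}
Let $(P_i,\varepsilon_iu_i)$ be minimal discs spanning $\gamma_{\varepsilon_i}$, with $\varepsilon_i\to0$, and impose a three-point condition. By Lemma \ref{Rellich}, the maps $(P_i,u_i)$ have bounded energy. They take $\partial D$ monotonically onto the \emph{fixed} Jordan curve $\gamma_1$. By the Courant--Lebesgue lemma, a subsequence of the $\sigma_i$ converges uniformly to some $\sigma$. The limit of $P_i$ has $\int|\nabla P|^2\le2\pi m$, so it is holomorphic and $\sigma\in\cH_m$. The boundary estimates for minimal surfaces are local, and short arcs of $\gamma_{\varepsilon_i}$ have uniformly bounded geometry. So the convergence is smooth. The same argument shows that the critical set of $W_\beta|_{\cH_m}$ is compact, hence finite.

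The Hessian of the integral $2\int|P_{\bar z}|^2$ in \eqref{Energy} at a point of $\cH_m$ is $4\int|\dot P_{\bar z}|^2$. It is given by a Fredholm operator $H^2\to H^1$, whose kernel is the tangent space to the Blaschke products. So $\cH_m$ is a non-degenerate manifold of minima of this integral. We apply Lyapunov--Schmidt reduction on a slice for $\mathrm{Aut}(D)$. Near a compact subset of $\cH_m$, the critical points of \eqref{Energy} correspond to those of a function $W_\beta+O(\varepsilon^2)$ on $\cH_m$, where the error is measured in $C^2$. The correspondence preserves index and nullity. Thus, for small $\varepsilon$, there is exactly one minimal disc near each critical point $\sigma$, and there are no others.

For such a disc, $(P,u)$ is $C^1$-close to the map $(B,u)$ determined by $\sigma$. That map is an immersion, because $du$ is invertible at each $z_j$. By Section \ref{LinSec}, $\gamma_\varepsilon$ is regular and the disc has Morse index $\ind_\sigma W_\beta$. It also has the same self-intersection number $I$ as $(B,u)$.

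To find $I$, perturb $B$ and $u$ so that the branch values are distinct and the double points are transverse and lie over regular values. The function
$$
\zeta\mapsto\prod_{z\ne z'\in B^{-1}(\zeta)}\big(u(z)-u(z')\big)
$$
extends continuously to $\bar D$ and has winding number $w(\beta)$ on $\partial D$. Each double point contributes twice its sign to the count of zeros. The branch value $\zeta_j$ contributes $+1$ if $du(z_j)$ preserves orientation, that is, if $\bar u_z(z_j)=0$. It contributes $-1$ otherwise. Hence $w(\beta)=2I+(m-1)-2n(\sigma)$.
\end{proof}

\section{The skein relation}\label{SkeinSec}
After an isotopy, a crossing change in a closed braid is realized by a smooth family $\beta^t$, $|t|\le t_0$, of the following kind. There are distinct parameters $\theta_a\equiv\theta_b\pmod{2\pi}$ such that, for small $s$,
$$
\beta^t(\theta_a+s)-\beta^t(\theta_b+s)=\omega(s,t):=\psi(s)-it.
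$$
Here $\psi$ is real, odd, strictly increasing, and flat at $0$. No other strands meet. The crossing is positive for $t>0$. Cutting $\beta^0$ at $\theta_a$ and $\theta_b$ and reconnecting gives braids $\beta_1,\beta_2$ with $m_1+m_2=m$ strands. They are smooth because $\psi$ is flat, and their closures are $K_1,K_2$.

By Lemma \ref{Generic}, we may perturb the family away from the crossing so that $\beta_1$ and $\beta_2$ are regular and all critical points for $\beta^0$ are simple.

Given $(\sigma_1,\sigma_2)\in\cH_{m_1}\times\cH_{m_2}$, each of the two covers has a distinguished boundary point, which corresponds to the crossing. For small $s$ and small $h>0$, put $\zeta=(1-h)e^{i(\theta_a+s)}$. Slit the two distinguished sheets radially from $\zeta$ to $\partial D$, and glue them crosswise. The result is an element $\sigma_1\#_{s,h}\sigma_2$ of $\cH_m$ with one new branch value, namely $\zeta$. When $\sigma_1$ and $\sigma_2$ are simple, $(\sigma_1,\sigma_2,s,h)$ are local coordinates on $\cH_m$.

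\begin{lem}\label{Nodal}
Let $\sigma^i$ be a critical point of $W_{\beta^{t_i}}|_{\cH_m}$. After passing to a subsequence, one of the following holds:
\begin{enumerate}
\item $\sigma^i$ converges in $\cH_m$;
\item $t_i\to0$ and $\sigma^i=\sigma_1^i\#_{s_i,h_i}\sigma_2^i$, where $s_i,h_i\to0$ and $\sigma_l^i$ converges to a critical point of $W_{\beta_l}|_{\cH_{m_l}}$ for $l=1,2$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $t_i\to t$ and that the branch values converge in $\bar D$. If all limits lie in $D$, then (1) holds. Suppose that one of them is $\zeta_*\in\partial D$, and let $U_\rho=D\cap B_\rho(\zeta_*)$ for small $\rho$. By the maximum principle, the components of $B^{-1}(U_\rho)$ are discs. So a component with $k$ sheets contains $k-1$ zeros of $B'$. Its boundary consists of $k$ strands over $\partial D$, joined cyclically by $k$ arcs over $D\cap\partial B_\rho(\zeta_*)$.

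By Lemma \ref{Rellich} the energy of $u$ is bounded. By the Courant--Lebesgue lemma, there are radii $\rho_i\to0$, enclosing all the branch values that tend to $\zeta_*$, for which the oscillation of $u$ on each of these arcs tends to $0$. Hence the $k$ strands of $\beta^t$ all meet over $\zeta_*$. If $k\ge2$, this forces $t=0$ and $k=2$, and the strands are those of the crossing.

So exactly one branch value tends to $\partial D$, and $\sigma^i$ has the stated form with $\sigma_l^i$ convergent. The functions $u$ are bounded. Away from the crossing they converge to the harmonic extensions of $\beta_1$ and $\beta_2$ on the limiting covers. The condition that $\varphi/B'$ be holomorphic passes to the limit.
\end{proof}

\begin{prop}\label{SkeinProp}
$\cN_{K_+}-q\,\cN_{K_-}=(1-q)q^{\mathrm{lk}}\cN_{K_1}\cN_{K_2}$.
\end{prop}
\begin{proof}
By Lemma \ref{Nodal}, after decreasing $t_0$, all critical points for $|t|\le t_0$ are simple. Around each of the finitely many pairs of critical points for $(\beta_1,\beta_2)$, choose a small closed coordinate ball $U\subset\cH_{m_1}\times\cH_{m_2}$. Choose these balls disjoint. For small $\eta>0$, consider the collar of covers $\sigma_1\#_{s,h}\sigma_2$ with $(\sigma_1,\sigma_2)\in U$ and $|s|\le\eta$. We determine the limit of $\fs_{\beta^t}$ on this collar as $h\to0$. All the limits below are uniform in $(\sigma_1,\sigma_2,s,t)$.

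At the old ramification points, $u$ converges to the harmonic extension, on the two separate covers, of the data obtained by cutting $\beta^t$ at $\theta_a+s$ and $\theta_b+s$. If $\eta$ and $t_0$ are small, the corresponding entries of $\fs_{\beta^t}$ are therefore as close as we like to $\fs_{\beta_1}\oplus\fs_{\beta_2}$.

At the new ramification point, rescale the base by $h^{-1}$. The two glued sheets converge to the double cover of a half-plane with one branch point. This cover is a disc with a coordinate $y$, in which the ramification point is $y=0$ and the two strands are opposite half-circles. The function $u$ converges to the bounded harmonic function whose values on these half-circles are $\beta^t(\theta_a+s)$ and $\beta^t(\theta_b+s)$. Up to a constant, it equals $\omega(s,t)G$, where $G$ is a fixed real harmonic function with $G_y(0)\ne0$. Hence
\begin{equation}\label{Face}
u_y(0)\to G_y(0)\,\omega(s,t),\qquad\bar u_y(0)\to G_y(0)\,\overline{\omega(s,t)}.
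\end{equation}
Both limits are non-zero on the boundary of the rectangle $Q=\{|s|\le\eta,\ |t|\le t_0\}$. On $Q$ they have degrees $\pm1$ of opposite signs.

Thus, for small $h_0$, the section has no zeros in $\partial(U\times Q)\times(0,h_0]$. Remove the parts of $Z_n\times[-t_0,t_0]$ that lie over $U\times Q\times(0,h_0)$. By Lemma \ref{Nodal}, the zero set of $\fs_{\beta^t}$ in what remains is compact. It meets the boundary only at $t=\pm t_0$ and inside the faces $U\times Q\times\{h_0\}$. So the difference between the degrees at $t=t_0$ and $t=-t_0$ is the sum of the degrees on these faces.

On a face, the degree is the product of the local degrees of $\fs_{\beta_1}$ and $\fs_{\beta_2}$ and the degree of the relevant map in \eqref{Face}. This holds up to an orientation sign, which is universal because all the coordinates other than $(s,t,h)$ are complex. The first map in \eqref{Face} occurs when the new ramification point belongs to $S$, which raises $n$ by one. The second occurs when it does not.

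Perturb $\beta^{\pm t_0}$ slightly to regular braids $\beta_\pm$. This does not change the degrees. Summing over $n$ and using \eqref{Sign}, we obtain
$$
\mathcal A_{\beta_+}-\mathcal A_{\beta_-}=\varsigma\,(1-q)\,\mathcal A_{\beta_1}\mathcal A_{\beta_2}
$$
for a universal sign $\varsigma$. To find it, take the $2$-braids with $w(\beta_\pm)=\pm1$. All four closures are unknots. Proposition \ref{Reduce} gives $\mathcal A_{\beta_+}=1$, $\mathcal A_{\beta_-}=q$ and $\mathcal A_{\beta_1}=\mathcal A_{\beta_2}=1$. So $\varsigma=1$.

In general, $w(\beta_\pm)=w(\beta_1)+w(\beta_2)+2\,\mathrm{lk}\pm1$. Multiply the last display by $q^{(w(\beta_+)-m+1)/2}$ and apply Proposition \ref{Reduce} to each term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Plateau}]
The knot invariant $\cN_K$ equals $1$ on the unknot and satisfies \eqref{Skein} at crossings of closed braids. Hence $\cN_K=\Gamma_K$. Now apply Proposition \ref{Degree} with $\lambda=0$ and $\lambda=1$.
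\end{proof}

\section{Asymptotic behavior of self-expanding ends}\label{EndSec}
From now on $\lambda=1$. On a self-expander let $\mathcal L=\Delta_\Sigma+\frac12\xb\cdot\nabla_\Sigma$. For a function $G$ on $\R^4$, \eqref{Exp} gives
\begin{equation}\label{Amb}
\mathcal LG=\tr_{T\Sigma}\nabla^2G+\tfrac12\xb\cdot\nabla G.
\end{equation}
So, for large $r$, the functions $r^{-M}$ with $M>0$, $r^{1/2}$, and $e^{-\mu r^2}$ with $0<\mu<\frac14$ are strict supersolutions of $\mathcal L-\frac13$. More precisely,
$$
\mathcal Le^{-\mu r^2}\le-\mu(1-4\mu)r^2e^{-\mu r^2}.
$$
In conformal coordinates, the differential inequalities used below have bounded coefficients. The maximum principle therefore applies across branch points.

On an end with $|A|=O(r^{-1})$, the Jacobi operator is $J=\mathcal L^\perp-\frac12+O(r^{-2})$. By Kato's inequality, the maximum principle applies to $|v|$. Let $X_\mu$ denote the space of normal sections whose scale invariant $C^{2,\alpha}$ norms on balls of radius $1/r$ are $O(e^{-\mu r^2})$. On such balls the coefficients of $r^{-2}J$ are uniformly controlled. The supersolution above and the Schauder estimates show that $r^{-2}J$ is an isomorphism from $X_\mu$, with Dirichlet conditions on $\{r\ge R_0\}$, to the corresponding $C^\alpha$ space. Its inverse is bounded uniformly for large $R_0$.

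\subsection{Model ends and confinement}

\begin{lem}\label{Ends}
Given a knot $K$ and $l\in\mathbb N$, there is an $R_0$ with the following property. Each knot $K'$ near $K$ has a self-expanding annulus $E_{K'}$ that is the normal graph over $\mathcal C(K')\setminus B_{R_0}$ of a section of size $O(r^{-1})$. This section is a $C^l$ function of $K'$. The bound holds uniformly after up to $l$ applications of $r\partial_r$, $\partial_\theta$ and differentiation in $K'$.
\end{lem}
\begin{proof}
Substitute the series $\sum_{j\ge1}r^{1-2j}u_j(\theta)$ into \eqref{Exp}. The term $\frac12(r\partial_r-1)$ multiplies $u_j$ by $-j$. Everything else at that order is determined by $K'$ and $u_1,\dots,u_{j-1}$. So the series exists, and a truncation of it solves \eqref{Exp} up to $O(r^{-M})$, with $M$ as large as we please.

Since $r^{-M}$ is a strict supersolution, the exterior Dirichlet problem for the linearized operator, with right hand side $O(r^{-M})$, has a solution of size $O(r^{-M})$. By the Schauder estimates at scale $1/r$, each derivative costs a factor of $r$. The nonlinear terms are then $O(r^{C-2M})$, with $C$ independent of $M$, and the contraction principle gives an exact solution. Each differentiation in $K'$ leads to a linear equation of the same kind and loses a fixed power of $r$. It suffices to take $M\gg l$.
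\end{proof}

\begin{lem}\label{Confine}
Let $E=E_K$. There are $R_1$ and $C$, locally uniform in $K$, with the following property. Let $\Sigma$ be a disc spanning $E\cap S_R$ with $R>2R_1$, or an expanding plane asymptotic to $K$, in which case we set $R=\infty$. Then $\Sigma\setminus B_{R_1}$ is a single normal graph over a domain in $E$, and its $X_{1/9}$ norm is at most $C$.
\end{lem}
\begin{proof}
\emph{Distance.} Let $F$ be homogeneous of degree one, positive and smooth off $\mathcal C(K)$, and equal to the distance to $\mathcal C(K)$ in a conical neighborhood of it. Off the cone we have $\nabla^2F\ge-C/r$, so $(\mathcal L-\frac12)F\ge-C/r$ by \eqref{Amb}. The maximum principle gives $F\le C$ on $\Sigma$. When $R=\infty$, apply it to $F-\epsilon r$ and let $\epsilon\to0$.

Hence, for large $r$, the distance $d$ to $E$ is bounded on $\Sigma$, and the nearest point projection $\pi$ to $E$ is smooth there. Let $e$ be the norm of the projection of $T\Sigma$ to the normal plane of $E$. The Hessian of $d$ has eigenvalue $0$ along $\nabla d$ and eigenvalue $1/d$ in the other normal direction. On $TE$ it is $O(r^{-1})$, with trace $-\mathbf H_E\cdot\nabla d+O(dr^{-2})$. Also $\xb\cdot\nabla d=2\mathbf H_E\cdot\nabla d+d$. So \eqref{Amb} gives, for large $r$,
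\begin{equation}\label{dIneq}
\mathcal Ld\ge\tfrac13d-Cr^{-1}|\nabla_\Sigma d|^2,\qquad\mathcal L(d^2)\ge e^2.
\end{equation}
Compare $d$ with multiples of $Ae^{-r^2/8}+\epsilon r^{1/2}$, where $A$ is chosen to dominate $d$ on a fixed large sphere. At a point of contact the barrier is bounded, because $d$ is. The gradient term in \eqref{dIneq} is then smaller than the margin by which the barrier is a supersolution. Letting $\epsilon\to0$, we get $d\le Ce^{-r^2/8}$.

\emph{Tilt.} By \eqref{Sub}, $s^{-2}|\Sigma\cap B_s|$ is non-decreasing, and it is bounded by a constant times the length of $K$. Integrate the second inequality in \eqref{dIneq} against a radial cutoff. There is no boundary term, because $d=0$ on $\partial\Sigma$. For large $s$ we obtain
$$
\int_{\Sigma\cap\{r>s\}}r^{10}(e+d)\le e^{-s^2/10}.
$$

\emph{Multiplicity.} Let $\xi\ge0$ be a function on $E$ supported in a unit ball in $\{r>s\}$. Let $Y$ be the non-negative multiple of $\nabla_Er$ that has $\operatorname{div}_EY=\xi$ and vanishes for $r\le s$. Apply the first variation formula on $\Sigma$ to $Y\circ\pi$. We have
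$$
\operatorname{div}_\Sigma(Y\circ\pi)=\xi\circ\pi+O\big((e+d)(|Y|+|\nabla Y|)\big),\qquad\mathbf H_\Sigma\cdot(Y\circ\pi)=O(re|Y|).
$$
The boundary term is at most $\int_{E\cap S_R}|Y|\le\int_E\xi$. When $R=\infty$ this holds in the limit, by the asymptotics of $\Sigma$. Therefore
$$
\int_\Sigma\xi\circ\pi\le\int_E\xi+Ce^{-s^2/10}\|\xi\|_{C^1}.
$$
On balls of radius $r^{-2}$, the area ratios of $\Sigma$ are thus at most $1+o(1)$, and at most $\frac12+o(1)$ at boundary points. Moreover $|\mathbf H_\Sigma|\le r/2$. Allard's interior and boundary regularity theorems \cite{Al1,Al2} show that $\Sigma$ is locally a graph of small slope over $E$. By the last display it has one sheet. The Schauder estimates and the bound on $d$ complete the proof.
\end{proof}

Since $l$ was arbitrary in Lemma \ref{Ends}, the end of an expanding plane is a graph over its cone of a section that is $O(r^{-1})$ together with all its derivatives in $r\partial_r$ and $\partial_\theta$.

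\subsection{Jacobi fields at infinity}
Fix an expanding plane $\Sigma$ asymptotic to $K$. Let $\psi$ be a smooth normal field of $K$ in $\mathbb S^3$. The linear version of Lemma \ref{Ends} gives a Jacobi field $V_\psi=r\psi+O(r^{-1})$ on the end of $\Sigma$. For hypersurfaces, the next lemma is due to Bernstein \cite{Be}; see \cite[Section 6]{BW1}, and \cite{Kh} for related results in higher codimension. We include a proof for our case.

\begin{lem}\label{Trace}
Let $u$ be a Jacobi field on the end with $u=o(r)$. Then $u\in X_\mu$ for all $\mu<\frac14$, and $r^3e^{r^2/4}u$ converges smoothly to a normal field $\tr_\infty u$ along $K$. The boundary term in Green's formula for $V_\psi$ and $u$ tends to $\pm\frac12\int_K\langle\psi,\tr_\infty u\rangle$. If $\tr_\infty u=0$, then $u=0$.
\end{lem}
\begin{proof}
The decay follows from the maximum principle, with barrier $Ae^{-\mu r^2}+\epsilon(r+C)$. On the end, use the coordinate $s=\log r$ and a coordinate $\theta$ that is constant along the gradient lines of $r$. Use a normal frame that is parallel along these lines. We have $|\xb^\perp|=2|\mathbf H|=O(r^{-1})$ and
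$$
e^{r^2/4}\mathcal Le^{-r^2/4}=\Delta_\Sigma-\tfrac12\xb\cdot\nabla_\Sigma-1-\tfrac14|\xb^\perp|^2.
$$
Hence $w=r^3e^{r^2/4}u$ satisfies \eqref{AppEq}. Taking $\mu=\frac15$ gives the growth bound required there. The remaining assertions follow from Proposition \ref{UC}.
\end{proof}

Let $\mathcal P$ be a separable Banach space of smooth normal fields along $K$, continuously and densely embedded in the space of all such fields. Let $\cV_\infty$ be the space of pairs $(\psi,v)$, where $\psi\in\mathcal P$ and $v$ is a Jacobi field on all of $\Sigma$ with $v-V_\psi=o(r)$.

\begin{cor}\label{JetsInf}
Both parts of Lemma \ref{Jets} hold for $\cV_\infty$, with $\psi$ in place of $\dot\gamma$.
\end{cor}
\begin{proof}
The second variation is coercive, in the space weighted by $e^{r^2/4}$, outside a compact set. So the Fredholm alternative holds. By Lemma \ref{Trace} the kernel $\cK$ is the space of Jacobi fields that are $o(r)$. Cutting off $V_\psi$, we see that $\psi$ occurs in $\cV_\infty$ exactly when it is orthogonal to $\tr_\infty\cK$. Also $\tr_\infty$ is injective. The proof of Lemma \ref{Jets} now applies, with $\tr_\infty$ in place of $\partial_\nu$.
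\end{proof}

\section{The count of expanding planes}\label{CountSec}
We first record a compactness property. Let $\Sigma_i$ be expanding planes asymptotic to $K_i\to K$, or discs spanning $E_K\cap S_{R_i}$ with $R_i\to\infty$. Lemma \ref{Confine} controls them outside $B_{R_1}$. The parts inside $B_{2R_1}$ are discs spanning curves that subconverge smoothly, so Lemma \ref{Compact} applies to these. Hence a subsequence converges to an expanding plane asymptotic to $K$.

\begin{prop}\label{Count}
If $K$ is regular, then it has finitely many expanding planes, and $\sum_\Sigma(-1)^{\ind(\Sigma)}q^{I(\Sigma)}=\Gamma_K(q)$.
\end{prop}
\begin{proof}
Let $\Sigma$ be one of the planes. For large $R$, the curve $\gamma_R=E_K\cap S_R$ is a normal graph over the boundary of a domain $\Omega_R\subset\Sigma$. By Lemma \ref{Confine}, the norm of these boundary data in $X_{1/10}$ tends to $0$ as $R\to\infty$. Put $\Omega_\infty=\Sigma$.

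For large $R\le\infty$, the Dirichlet problem for $J$ on $\Omega_R$ is uniformly invertible in $X_{1/10}$. If it were not, the maximum principle on the end would force a normalized sequence of almost solutions to concentrate on a compact set. Its limit would be a non-zero Jacobi field in $X_{1/10}$, contrary to non-degeneracy. By the contraction principle, a fixed ball in $X_{1/10}$ contains exactly one self-expanding graph over $\Omega_R$ with boundary $\gamma_R$. Its norm tends to $0$. For $R=\infty$ the same argument shows that $\Sigma$ is isolated.

By compactness and the bound in $X_{1/9}$, there are finitely many planes. For the same reasons, when $R$ is large every disc spanning $\gamma_R$ is one of the graphs just constructed. Such a graph has the same self-intersection number as $\Sigma$. The second variation is uniformly coercive outside a fixed compact set, and it has no kernel on $\Sigma$. So the graph is non-degenerate and has the same index as $\Sigma$. The curve $R^{-1}\gamma_R$ is isotopic to $K$, and Theorem \ref{Plateau} gives the formula.
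\end{proof}

\begin{prop}\label{Dense}
The regular knots are open and dense.
\end{prop}
\begin{proof}
Openness follows from compactness. Indeed, branch points persist in the limit. So do Jacobi fields that are $o(r)$, because they decay uniformly by the maximum principle.

To prove density, fix $K$ and a space $\mathcal P$ as above. For small $p\in\mathcal P$, let $K_p$ be the normal graph of $p$ over $K$, and put $E_p=E_{K_p}$. We describe the planes near a given one as the zeros of a Fredholm map.

Fix large radii $R_2<R_3$. By the implicit function theorem in $X_{1/10}$, small normal data on $E_p\cap S_{R_2}$ extend uniquely to a small self-expanding graph over $E_p\setminus B_{R_2}$. The extension is a $C^l$ function of $p$ and the data. By Lemma \ref{Confine}, if $R_2$ is large, the end of every plane asymptotic to $K_p$ arises in this way.

A small normal section $\eta\in H^\kappa$ over $E_p\cap S_{R_3}$ determines a curve $\gamma_{p,\eta}$. Let $f$ be the harmonic map with boundary values $\gamma_{p,\eta}\circ\sigma$. For $(p,\eta,\sigma)$ close to the data of a given plane, the image of $f$ near $S_{R_2}$ is a graph over $E_p$. Extend the values of this graph on $E_p\cap S_{R_2}$ outwards as above, and let $\mathcal T(p,\eta,\sigma)$ be the values of the extension on $E_p\cap S_{R_3}$. By interior estimates, the derivative of $\mathcal T$ in $(\eta,\sigma)$ is compact. Every nearby plane gives a zero of
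$$
\mathcal F(p,\eta,\sigma)=\big(\Psi(\gamma_{p,\eta},\sigma),\ \eta-\mathcal T(p,\eta,\sigma)\big),
$$
and $D_{(\eta,\sigma)}\mathcal F$ is Fredholm.

Consider an element of $\ker D\mathcal F$ at a plane. Its interior and exterior Jacobi fields agree on both boundary circles of the annulus between $S_{R_2}$ and $S_{R_3}$. By the maximum principle they agree on the annulus. So $\ker D\mathcal F$ consists of an element of $\cV_\infty$ together with a solution $\alpha$ of \eqref{Lin} with prescribed conormal component. By Corollary \ref{JetsInf}, the proof of Proposition \ref{Branch} applies with $\mathcal F$ in place of $\Psi$. Thus the $p$ for which some plane is branched form a meager set.

Near an unbranched plane, the same proof gives a manifold $\mathcal M$ that contains the nearby zeros of $\mathcal F$ and whose projection to $\mathcal P$ has index $3$. At each nearby plane, $\ker D\mathcal F\subset T\mathcal M$. Both spaces project to $\mathcal P$ with index $3$, so they coincide. If $p$ is a regular value of $\mathcal M\to\mathcal P$, then $\cV_\infty\to\mathcal P$ is onto. Having index $0$, it is also injective, and so the plane is non-degenerate. Countably many such manifolds cover all unbranched planes. By the Sard--Smale theorem \cite{Sm}, $K_p$ is regular for a residual set of $p$.
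\end{proof}

\begin{proof}[Proof of Theorem \ref{Main} and Corollaries \ref{Cor1} and \ref{Cor2}]
The theorem is the combination of Propositions \ref{Count} and \ref{Dense}. Suppose that $\Gamma_K\ne1$. As $\Gamma_K(1)=1$ and $\Gamma_K'(1)=0$, the polynomial $\Gamma_K$ is not a monomial, and $\sum|c_j|$ is odd. This gives Corollary \ref{Cor1}.

For Corollary \ref{Cor2}, approximate $K$ by regular knots. For each $j$ with $c_j\neq0$, compactness gives an expanding plane asymptotic to $K$ that is a limit of planes with $I=j$. It is either branched or has $I=j$.
\end{proof}

\appendix
\section{Unique continuation at infinity}
On $[s_0,\infty)\times\mathbb S^1$, let $a=\frac12e^{2s}$ and consider a vector-valued solution of
\begin{equation}\label{AppEq}
\mathcal Dw:=w_{ss}+(cw_\theta)_\theta-aw_s=B_0w+B_1w_s+B_2w_\theta.
\end{equation}
We assume that $c=1+O(e^{-2s})$ is scalar and that the matrices $B_i$ are $O(1)$. We assume the same bounds for all derivatives of $c-1$ and of the $B_i$.

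\begin{prop}\label{UC}
Suppose that $w$ and all its derivatives are $O(e^{a/9})$. Then $w(s,\cdot)$ converges smoothly as $s\to\infty$, and $w_s=O(e^{-2s})$. If the limit is $0$, then $w=0$.
\end{prop}
\begin{proof}
We may increase $s_0$ freely. The function $N=\sum_{j\le l}|\partial_\theta^jw|^2$ satisfies $\mathcal DN\ge-C_lN$. For large $s$, both $2-e^{-s}$ and $e^{a/4}$ are supersolutions of $\mathcal D+C_l$, and $N=o(e^{a/4})$. So all $\theta$-derivatives of $w$ are bounded.

Now read \eqref{AppEq} as a first order ordinary differential equation for $w_s$. Its homogeneous solutions grow faster than $e^{a/3}$. Hence $w_s$ and its $\theta$-derivatives are $O(1/a)$, which gives the limit. If the limit is $0$, then $w=O(e^{-2s})$ together with its $\theta$-derivatives. Repeating the argument shows that $w$ and its derivatives are $O(e^{-ks})$ for every $k$.

Let $\chi(s)$ vanish near $s_0$ and equal $1$ for $s\geq s_0+1$. For large $k$, put $\phi=k(s+e^{-s})$, $v=e^\phi\chi w$ and $F=e^\phi\mathcal D(\chi w)$. Then $F=Sv-\mu v_s$, where
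$$
\mu=2\phi'+a,\qquad Sv=v_{ss}+(cv_\theta)_\theta+Vv,\qquad V=(\phi')^2+a\phi'-\phi''.
$$
We have $|F|^2/\mu\ge\mu|v_s|^2-2Sv\cdot v_s$ and $V'\ge k^2e^{-s}+ka$. Integrating by parts gives
$$
\mathcal I:=\int\mu|v_s|^2+(k^2e^{-s}+ka)|v|^2\le\int\frac{|F|^2}{\mu}+C\int e^{-2s}|v_\theta|^2.
$$
Pairing $F$ with $e^{-2s}v$ gives
$$
\int e^{-2s}|v_\theta|^2\le Ce^{-s_0}\Big(\mathcal I+\int\frac{|F|^2}{\mu}\Big).
$$
For large $s_0$ it follows that $\mathcal I+e^{s_0}\int e^{-2s}|v_\theta|^2\le C\int|F|^2/\mu$.

Where $\chi=1$, equation \eqref{AppEq} gives
$$
|F|^2/\mu\le C\big(k|v|^2+|v_s|^2+e^{-2s}|v_\theta|^2\big).
$$
For large $s_0$, independent of $k$, this is absorbed by the left hand side. So $\int_{s>s_0+2}e^{2\phi}|w|^2\le Ce^{2\phi(s_0+1)}$, with $C$ independent of $k$. Letting $k\to\infty$ shows that $w$ vanishes for large $s$. By unique continuation it vanishes everywhere.
\end{proof}

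\end{document}
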